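# Tilting and the local lifting problem: the classification of Oort groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every dihedral group of order $2p^n$ is a local Oort group in characteristic $p$, including $p=2$. This completes the classification of local and global Oort groups conjectured by Chinburg, Guralnick and Harbater. We also prove Obus's generalized Oort conjecture and Saïdi's conjecture on lifting cyclic covers in towers. The method is to tilt the branch points of a Kummer cover. Good reduction then becomes a finite system of polynomial equations in characteristic $p$, which we show is a complete intersection.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. Put $W=W(k)$ and $K_0=W[1/p]$. A *local action* is a faithful $k$-linear action of a finite group $G$ on $k[[z]]$. It *lifts* if it is the reduction of an action on $R[[Z]]$ for some discrete valuation ring $R$ finite over $W$. The group $G$ is a *local Oort group* if all its local actions lift, and an *Oort group* if all its faithful actions on smooth projective curves over $k$ lift. We write $D_q$ for the dihedral group of order $2q$.

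The generic fibre of a lift is a Galois cover of an open $p$-adic disc by an open disc. Temkin [Te] showed that the metric structure of a wild cover of Berkovich curves is governed by Herbrand functions. The local lifting problem is the corresponding existence question: which wild ramification occurs at the boundary of a cover of discs?

### Previous results

* Cyclic groups are local Oort groups. This is Oort's conjecture, proved by Obus–Wewers [OW] and Pop [Po], after [SOS] and [GM].
* A local Oort group must be cyclic, $D_{p^n}$, or $A_4$ with $p=2$ [CGH2], [BrW]. The group $A_4$ is local Oort [O2].
* The dihedral groups known to be local Oort were $D_p$ [BoW], [Pa], $D_4$ [We], $D_9$ [O1], $D_{25}$ and $D_{27}$ [DDKOT], and most recently $D_{p^2}$ for all odd $p$ (Kalita–Ray [KR]).
* Obus [O1] conjectured a lifting criterion for groups with cyclic Sylow $p$-subgroup. Apart from the groups above, it was known when that subgroup has order $p$ [BWZ], and for special ramification jumps [O1], [KR]. A counterexample for $D_{125}$ was claimed in [KT]. Dang and Vasiu [DV] showed that the criterion behind it is false.
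* Saïdi [Sa] conjectured that every lift of a subcover of a cyclic cover extends to the whole cover. Dang proved this for certain $\mathbb Z/4$-covers, proved the equal characteristic analogue, and showed that the Hurwitz tree obstruction vanishes [Da].

### New results

Let $G=P\rtimes\mathbb Z/m$ act faithfully on $k[[z]]$, where $P\ne1$ is a cyclic $p$-group and $p\nmid m$. Let $u_1$ be the first ramification jump of $P$.

**Theorem A** (Obus's conjecture). *The action lifts if and only if $G$ is cyclic or $u_1\equiv-1\pmod m$.*

Necessity is the known Katz–Gabber–Bertin obstruction [O1, §1.2]. We prove sufficiency.

**Theorem B** (lifting in towers). *The following hold after a finite extension of $R$.*

1. *Suppose $u_1\equiv-1\pmod m$, and let $P'\subset P$ be a subgroup. Every lift of the action of $G/P'$ on $k[[z]]^{P'}$ is the quotient of a lift of the action of $G$.*
2. *(Saïdi's conjecture.) Let $Y\to X$ be a cyclic cover of smooth projective curves over $k$. Every lift of a subcover $Y'\to X$ is a quotient of a lift of $Y\to X$.*

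**Theorem C.** *For $p=2$, every local action of $D_{2^n}$ lifts.*

**Corollary D.** *Among groups admitting a local action, the local Oort groups are exactly the cyclic groups, the groups $D_{p^n}$, and $A_4$ when $p=2$. A finite group is an Oort group if and only if each of its subgroups of the form $(p\text{-group})\rtimes\mathbb Z/m$, $p\nmid m$, is on this list.*

*Proof.* For $D_{p^n}$ with $p$ odd, $u_1$ is odd [O1, §1.2]. So the first statement follows from Theorems A and C and the results quoted above. In the second, necessity is proved in [CGH1], and sufficiency follows from the local–global principle (§2.2). ∎

The proofs do not use [OW] or [Po], so they also give a new proof of Oort's conjecture. They give no bound on the ring $R$.

### Method

Section 3 shows that $Y^{p^n}=\prod(t-y_i^\sharp)^{c_i}$ has étale reduction exactly when all the sums $\sum c_i[y_i]^j$ are divisible by $[\varepsilon]-1$ in $A_{\inf}/p^n$. The quotients determine the reduction. Section 4 solves for the $y_i$, one power of $p$ at a time, by a dimension count. The construction is compatible with $t\mapsto\gamma t$ and with $t\mapsto t^{-1}$. This gives Theorems A and B, and Theorem C when the quadratic subextension has minimal conductor. Section 6 reduces Theorem C to that case by a deformation in characteristic 2.

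Several devices are borrowed. The use of Artin–Hasse exponentials follows Sekiguchi–Suwa theory and [Ma], [Pu]. The operator $\ell$ in §3 comes from explicit reciprocity laws, and the map $\Theta$ appears in [BMS, §3]. Representing Witt covectors by integrals, as in Lemma 4.2, goes back to Fontaine. Deforming first in equal characteristic is Pop's strategy [Po], also used in [We].

## 2. Preliminaries

### 2.1. Characters

Galois characters have $p$-power order and values in $\mathbb Q_p/\mathbb Z_p$. Brackets $[\,\cdot\,]$ denote Teichmüller representatives, and $\varphi$ denotes Frobenius.

Let $F$ be a field of characteristic $p$. An element $f\in W(F^{\rm perf})[1/p]$ has an Artin–Schreier–Witt character $\langle f\rangle$. It depends only on $f$ modulo $W(F^{\rm perf})$ and the image of $\varphi-1$. For perfect fields we identify $W_n$ with $p^{-n}W/W$. Thus for $f\in W_n(F)$, the character $p\langle f\rangle$ is that of the truncation of $f$ to $W_{n-1}(F)$.

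Every character of $k((w))$ has a unique *standard form*
$$\chi=\Big\langle\sum_{j>0,\ p\nmid j}f_j[w]^{-j}\Big\rangle,\qquad f_j\in K_0/W\text{ almost all zero}.$$
This form gives the unique extension of $\chi$ to a character of $k(w)$ unramified away from $w=0$. The Swan conductor, or largest upper jump, is (see [O1, §2])
$$\operatorname{sw}\chi=\max\{jp^i: p^if_j\ne0\}.\tag{2.1}$$
In particular $\operatorname{sw}\chi\ge p\operatorname{sw}(p\chi)$. The *conductor* is $\operatorname{sw}\chi+1$ if $\chi\neq0$, and $0$ otherwise.

### 2.2. Lifting criteria

Every local action occurs at a totally ramified point of a Galois cover of $\mathbb P^1$ that has at most one other branch point, which is tame. This is its Harbater–Katz–Gabber (HKG) cover [Ka].

The *local–global principle* says the following. Given a Galois cover $Y\to X$ and a smooth lift $\mathcal X$ of $X$, lifting the cover over $\mathcal X$ is equivalent to lifting its local extensions over the completed local rings of $\mathcal X$. See [O3, §3] and [Sa, §1.2].

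**Lemma 2.1.** *Let $R$ be a complete discrete valuation ring with residue field $k$. Let $\mathcal Z\to\mathcal X$ be a Galois cover of smooth projective $R$-curves, separable on the special fibre. Let $\chi$ be a character of order $p^n$ of the function field of $\mathcal Z$ that cuts out a Galois extension of the function field of $\mathcal X$. Assume that:*

* *$\chi$ is unramified at the generic point of $\mathcal Z_k$, with reduction $\bar\chi$ of order $p^n$;*
* *for every $i$, the conductor of $p^i\chi$ on the geometric generic fibre has degree at most that of $p^i\bar\chi$.*

*Then, after a finite extension of $R$, the normalization $\mathcal Y$ of $\mathcal Z$ in this extension is smooth. The Galois cover $\mathcal Y\to\mathcal X$ reduces to the cover $\bar Y\to\mathcal X_k$ defined by $\bar\chi$.*

*Proof.* We may assume that the generic fibre of $\mathcal Y$ is smooth. The special fibre is integral, with normalization $\bar Y$. Its arithmetic genus is the genus of the generic fibre, which is at most $g(\bar Y)$ by the conductor–discriminant formula. Hence the special fibre is $\bar Y$. The generic point of $\mathcal X_k$ is unramified and inert, so reduction identifies the Galois groups. ∎

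**Lemma 2.2.** *Let $V$ be a valuation ring with algebraically closed fraction field and residue field $k$. Let $S\subset\mathbb A^M_V$ be defined by $c$ equations, with $\dim S_k\le M-c$. Then every $k$-point of $S$ lifts to a $V$-point.*

*Proof.* Add $M-c$ equations so that the point becomes isolated in the special fibre. Near the point, the resulting scheme is a relative complete intersection, so it is flat [St, Tags 00ST, 00SW]. Since $V$ is henselian, its local ring there is finite and flat over $V$. The quotient of this ring by a minimal prime is $V$. ∎

### 2.3. Dihedral characters in characteristic 2

Let $L/K$ be a separable quadratic extension in characteristic 2, with involution $\sigma$ and character $\vartheta_0$. Call a character of $L$ *dihedral* if it has the form $(1-\sigma)\chi_1$.

Let $\bar Y\to\bar Z\xrightarrow{\pi}\mathbb P^1$ be the HKG cover of a local $D_{2^n}$-action. Here $\bar Z$ is the quotient by a cyclic subgroup of index 2. Let $\bar V\subset\bar Z$ be the complement of the ramified point, and let $\bar\chi$ be a character defining $\bar Y\to\bar Z$. Then
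$$\bar\chi=(1-\sigma)\langle\bar h\rangle\quad\text{for some }\bar h\in W_n(\mathcal O(\bar V)).\tag{2.2}$$
Indeed, the cover defines a class in $H^1(\mathbb A^1,(\mathbb Z/2^n)^-)$ restricting to $\bar\chi$, where the superscript denotes the sign twist. Now use the sequence $0\to\mathbb Z/2^n\to\pi_*\mathbb Z/2^n\to(\mathbb Z/2^n)^-\to0$ and the vanishing of $H^2(\mathbb A^1,\mathbb Z/2^n)$.

**Lemma 2.3.** *Let $K$ be complete and discretely valued, with algebraically closed residue field. Let $2e$ be the different exponent of $L/K$, and let $\chi$ be dihedral.*

1. *The conductor of $\chi$ is even. Write it as $2c(\chi)$.*
2. *If $2\chi\ne0$, then $c(\chi)\ge2c(2\chi)+e-1$.*
3. *If $c(\chi)=2l+e+1$ with $l\ge0$, then $c(2\chi)=l+1$.*
4. *Let $\vartheta$ be a character of $K$ with $2\vartheta=0$ and conductor $2j$. Then $\vartheta|_L$ is dihedral and $c(\vartheta|_L)\le\max(j,2j-e)$. Equality holds unless $\vartheta+\vartheta_0$ has smaller conductor than $\vartheta$.*

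*The numerical statements in (2)–(4) also hold for all characters of $K$, with $e=0$ and with $c$ the conductor.*

*Proof.* In Serre's local class field theory [Se], characters of $L$ correspond to isogenies of the unit group $U_L$. The conductor is the least $i$ for which the isogeny splits over $U_L^i$. A dihedral character comes from $T=U_L/U_K$.

Choose a uniformizer $z$ of $L$ with $z^2=az+a'$, so that $v_K(a)=e$ and $v_K(a')=1$. Elements of $T$ are uniquely represented by $1+yz$ with $y\in\mathcal O_K$. Both $U_L^{2l}$ and $U_L^{2l+1}$ map onto $T^l=\{v_K(y)\ge l\}$, with connected kernel. This proves (1), and shows that $c(\chi)$ is the least $l$ for which $\chi$ splits over $T^l$.

Squaring on $T$ is $y\mapsto ay^2/(1+a'y^2)$. It maps $T^l$ into $T^{2l+e}$ and induces a bijection $T^l/T^{l+1}\to T^{2l+e}/T^{2l+e+1}$. This gives (2) and (3). For $e=0$, argue in the same way with $U_K$.

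For (4), choose $y\in L$ with $\sigma y=y+1$. Then $f=(1-\sigma)(yf)$ for $f\in K$, so $\vartheta|_L$ is dihedral. Let $2j'$ be the conductor of $\vartheta+\vartheta_0$. The induction formula for conductors gives $c(\vartheta|_L)=j+j'-e$. The two largest of $j,j',e$ are equal, and (4) follows. ∎

## 3. Étale reduction of Kummer covers

Let $C$ be the completed algebraic closure of $K_0$, with valuation ring $\mathcal O$ and maximal ideal $\mathfrak m$. Its tilt $C^\flat$ is algebraically closed of characteristic $p$, with valuation ring $\mathcal O^\flat$, maximal ideal $\mathfrak m^\flat$ and residue field $k$. The map $\mathcal O^\flat\to\mathcal O$, $y\mapsto y^\sharp$, is multiplicative and surjective.

Put $A=W(\mathcal O^\flat)$ and $A_n=A/p^n$. Let $\theta:A\to\mathcal O$ be the ring map with $\theta[y]=y^\sharp$. Fix $\varepsilon=(1,\zeta_p,\zeta_{p^2},\dots)\in\mathcal O^\flat$ and put
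$$\mu=[\varepsilon]-1,\qquad \xi=\mu/\varphi^{-1}(\mu),\qquad\tilde\xi=\varphi(\mu)/\mu .$$
Then $\xi$ generates $\ker\theta$, the element $\mu$ is a unit in $W_n(C^\flat)$, and $|(\varepsilon-1)^\sharp|=|p|^{p/(p-1)}$; see [BMS, §3]. A bar denotes reduction along $A\to W$, which sends $\mu$ to $0$ and $\tilde\xi$ to $p$.

Fix $t_0\in\{0,1\}$, and put $s=1/t$ and $v=1/(t-t_0)$. Let $\mathcal A$ be the $(p,[\varpi])$-adic completion of $A[v]$, where $0\neq\varpi\in\mathfrak m^\flat$. It is a subring of $A[[v]]=A[[s]]$. The rule $\varphi(t)=t^p$ extends $\varphi$ to a Frobenius lift on $\mathcal A$, and $\theta$ extends to $\mathcal A\to\mathcal A/\xi=\mathcal O\langle v\rangle$. An element $f\in\mathcal A$ has a reduction $\bar f\in W_n(k)[v]$. We regard it as an element of $W_n(k(t))$ through $t\mapsto[t]$.

**Proposition 3.1.** *Let $y_1,\dots,y_r\in t_0+\mathfrak m^\flat$, and let $c_1,\dots,c_r$ be integers with sum zero. Put*
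$$\Phi=\prod_i(t-y_i^\sharp)^{c_i},\qquad M_j=\sum_ic_i[y_i]^j .$$
*The cover $Y^{p^n}=\Phi$ of the disc $|v|\le1$ extends to a finite étale cover of $\mathcal O\langle v\rangle$ if and only if every $M_j$ is divisible by $\mu$ in $A_n$.*

*In that case write $M_j=\mu\eta_j$ in $A_n$. Then*
$$\bar f=\sum_{p\nmid j}\bar\eta_j\,s^j/j$$
*lies in $W_n(k)[v]$, and the reduction of the cover has character $\langle\bar f\rangle$, up to a factor in $\mathbb Z_p^\times$.*

*Proof.* **Step 1: exponentials.** Let $\mathrm{AH}(T)=\exp\sum_iT^{p^i}/p^i$. We will use the following fact, for $a\in\mathcal O$.

$(*)$ *If $\mathrm{AH}(aT)$ is a $p$-th power in $\mathcal O[[T]]$, then $|a|\le|p|^{p/(p-1)}$. If $|a|=|p|^{p/(p-1)}$, it is not a $p$-th power in $\mathcal O\langle T\rangle$.*

Indeed, a change of coordinate turns $\mathrm{AH}(aT)$ into $1+aT$, and $\left|\binom{1/p}{j}\right|=|p|^{-(pj-1)/(p-1)}$ when $j$ is a power of $p$.

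Let $B$ be a $p$-adically complete, $p$-torsion-free $\mathcal O$-algebra. For $w=(w_i)$ in $\bigcup_{a\in\mathfrak m}[a]W(B)$, put $E(w)=\prod_i\mathrm{AH}(w_i)$. The formal identity
$$E([T]w)=\exp\sum_i\mathrm{gh}_i(w)\,T^{p^i}/p^i,$$
where $\mathrm{gh}_i$ are the ghost components, shows that $E$ takes sums to products. Clearly $E([a]W(B))\subset1+aB$ and $E(Vw)=E(w)$. Hence $E(V(w)w')=E(wF(w'))$, where $F$ and $V$ are Frobenius and Verschiebung.

Now let $\mathcal B$ be finite étale over $\mathcal A$. The Frobenius lift extends uniquely to $\mathcal B$. Dwork's lemma gives a ring map $\Theta:\mathcal B\to W(\mathcal B/\xi)$ with ghost components $\theta\varphi^i$. Comparing ghost components gives
$$\Theta\varphi=F\Theta,\qquad\Theta[y]=[y^\sharp],\qquad\Theta(\mu)=0,\qquad\Theta(\xi)=V(1).$$

Let $J=\bigcup_{\varpi\in\mathfrak m^\flat}[\varpi]\mathcal B$. If $pw\in J$ then $w\in J$, because $\mathcal B/p$ has no $\varpi$-torsion. Every element of $W(\mathfrak m^\flat)$ is congruent to an element of $J\cap A$ modulo any given power of $p$. For $w\in J$ put $\mathcal E(w)=E(\Theta w)$.

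Choose $\alpha\in J\cap A$ with $\alpha\equiv\mu\pmod{p^n}$. Since $\xi\varphi^{-1}(\mu)=\mu$, we can write $\xi\varphi^{-1}(\alpha)-\alpha=p^n\beta$ with $\beta\in J\cap A$. Also $\Theta(\xi\varphi^{-1}\alpha)=V\Theta(\alpha)$. Therefore
$$\mathcal E(\beta z)^{p^n}=\mathcal E\big(\alpha(\varphi z-z)\big)\qquad\text{for all }z\in\mathcal B.\tag{3.1}$$
In particular $\zeta=\mathcal E(\beta)\in\mathcal O$ satisfies $\zeta^{p^n}=1$.

**Step 2: for $f\in\mathcal A$, the cover $Y^{p^n}=\mathcal E(\alpha f)$ is the étale lift of $\langle\bar f\rangle$.** Solve $n$ successive Artin–Schreier equations. This gives a connected finite étale Galois $\mathcal A$-algebra $\mathcal B$ and $z,h\in\mathcal B$ with
$$f=\varphi z-z+p^nh.$$
By (3.1), the element $Y=\mathcal E(\beta z+\alpha h)$ satisfies $Y^{p^n}=\mathcal E(\alpha f)$.

Let $g\in\operatorname{Gal}(\mathcal B/\mathcal A)$. Then $gz-z$ is fixed by $\varphi$ modulo $p^n$. So $gz=z+c(g)+p^nz_1$ for an integer $c(g)$ and some $z_1\in\mathcal B$, and then $gh=h-(\varphi z_1-z_1)$. By (3.1),
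$$gY=\zeta^{c(g)}Y.$$
Applying $\Theta$ and reducing modulo $\mathfrak m$ shows that $c\bmod p^n$ is the Artin–Schreier–Witt character of $\bar f$.

It remains to show that $\zeta$ is primitive. It does not depend on $t_0$ or $f$, so take $t_0=0$ and $f=v$. If $\zeta^{p^{n-1}}=1$, then $Y^{p^{n-1}}$ is Galois invariant, so $\mathcal E(\alpha v)$ is a $p$-th power in $\mathcal O\langle v\rangle$. But $\alpha-[\varepsilon-1]\in pJ$. Hence $\mathcal E(\alpha v)$ equals $\mathrm{AH}((\varepsilon-1)^\sharp v)$ up to a $p$-th power, contradicting $(*)$.

**Step 3: an inverse to $\mathcal E$.** For a unit $U$ of $\mathcal A$, put $\ell(U)=p^{-1}\log(U^p/\varphi U)\in\mathcal A$. We claim that if $U\in1+J$, then
$$\ell(U)\in J\quad\text{and}\quad\mathcal E(\ell(U))=\theta(U).\tag{3.2}$$
Write $U=1+[\varpi]g$. In $\mathcal A[[T]]$, with $\varphi(T)=T^p$, we have $\ell(1+Tg)=\sum_{j\ge1}l_jT^j$ with $l_j\in\mathcal A$. Since $\ell=(1-\varphi/p)\log$,
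$$\log(1+Tg)=\sum_{j\ge1}\sum_{i\ge0}\varphi^i(l_j)\,T^{jp^i}/p^i .$$
Applying $\theta$ and exponentiating gives $1+T\theta(g)=\prod_jE([T^j]\Theta l_j)$. Substituting $T=\varpi^\sharp$ proves (3.2).

**Step 4: sufficiency.** Suppose $M_j=\mu\eta_j$ in $A_n$ for all $j$. Put
$$\tilde\Phi=\prod_i\big(1-([y_i]-t_0)v\big)^{c_i}=\prod_i(1-[y_i]s)^{c_i}\in\mathcal A^\times .$$
Then $\theta(\tilde\Phi)=\Phi$. Since $M_{pj}=\varphi(M_j)$, we have $\ell(\tilde\Phi)=-\sum_{p\nmid j}M_js^j/j$.

So the coefficients of $\ell(\tilde\Phi)$, as a series in $v$, are divisible by $\mu$ in $A_n$. The quotients still tend to zero, because $\mu$ is a unit in $W_n(C^\flat)$. Thus $\ell(\tilde\Phi)\equiv-\mu f\pmod{p^n}$ for some $f\in\mathcal A$, and its reduction is the stated $\bar f$.

Since $[y_i]-t_0\in W(\mathfrak m^\flat)$, there is $U\in1+J$ with $U\equiv\tilde\Phi\pmod{p^{n+2}}$. Then $\theta(U)/\Phi$ is a $p^n$-th power, and $\ell(U)+\alpha f\in J\cap p^n\mathcal A=p^nJ$. By (3.2), $\Phi$ equals $\mathcal E(\alpha f)^{-1}$ up to a $p^n$-th power. Now apply Step 2.

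**Step 5: necessity.** An étale cover splits over $\mathcal O[[s]]$, so $\Phi$ is a $p^n$-th power in $1+s\mathcal O[[s]]$. The Artin–Hasse isomorphism
$$\prod_{p\nmid j}W(\mathcal O)\to1+s\mathcal O[[s]],\qquad(w_j)\mapsto\prod_jE([s^j]w_j),$$
sends $(-\Theta(M_j)/j)_j$ to $\Phi$. Hence $\Theta(M_j)\in p^nW(\mathcal O)$ for $p\nmid j$. Applying $F$, this holds for all $j$.

It suffices to show that $\Theta(w)\in p^nW(\mathcal O)$ implies $w\in(\mu,p^n)$. Write $w\equiv[y]\pmod p$. Then $\mathrm{AH}(y^\sharp T)$ is a $p$-th power in $\mathcal O[[T]]$, so $\varepsilon-1$ divides $y$ by $(*)$. Thus $w=\mu w_0+pw_1$, and $\Theta(w_1)\in p^{n-1}W(\mathcal O)$. Conclude by induction. ∎

## 4. Solving the tilted problem

We treat two cases together. In each, a group $H$ acts on the $t$-line, $\kappa:H\to\mathbb Z_p^\times$ is a homomorphism, and $x$ is a coordinate on the quotient.

* **Case T.** Here $m\mid p-1$, and the group $H\subset\mathbb Z_p^\times$ of $m$-th roots of unity acts by $t\mapsto\gamma t$. Put $\kappa(\gamma)=\gamma$, $t_0=0$, $x=t^m$ and $b=t^{m-1}$.
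* **Case D.** Here $p=2$, and $H=\{1,\sigma\}$ acts by $\sigma t=t^{-1}$. Put $\kappa(\sigma)=-1$, $t_0=1$, $x=t+t^{-1}-2$ and $b=t-t^{-1}$.

The action of $H$ on points commutes with $y\mapsto[y]$ and $y\mapsto y^\sharp$. Put $N=b\,\mathbb Z_p[x]$, and define
$$\operatorname{pr}:\mathbb Z_p[t]\to N,\qquad\operatorname{pr}(g)=\sum_{h\in H}\kappa(h)\,g(ht).$$
Both $\mathbb Z_p[x]$ and $N$ are stable under $\varphi$. In Case D we have $\varphi(x)=x(x+4)$ and $\varphi(b)=b(x+2)$.

Let $\Lambda$ be $A_n$ or $W_n(k)$, and put $N_\Lambda=N\otimes\Lambda$. Let $y_1,\dots,y_d$ lie in $\mathcal O^\flat$ or in $k$ respectively, and let them be units in Case D. Repetitions are allowed. Put $Q=\prod_i\big(x-x([y_i])\big)$.

A *solution supported on $y_1,\dots,y_d$* is a $\Lambda$-linear map $\eta:N_\Lambda/QN_\Lambda\to\Lambda$ such that
$$\eta(\varphi g)=\tilde\xi\,\varphi(\eta(g))\qquad\text{for all }g\in N_\Lambda.\tag{4.1}$$
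Each factor $x-x([y_i])$ divides its image under $\varphi$. Hence $\varphi$ acts on $N_\Lambda/QN_\Lambda$, and it suffices to check (4.1) on the $d$ basis elements $b,bx,\dots,bx^{d-1}$. This is what makes the problem finite.

**Lemma 4.1.** *Let $\eta$ be an $A_n$-valued solution supported on $y_1,\dots,y_d$. Then there are $a_i\in\mathbb Z/p^n$ with*
$$\mu\,\eta(g)=\sum_ia_i\,g([y_i])\qquad\text{for all }g\in N.$$
*They are unique if we require $a_i=0$ whenever $b(y_i)=0$ or $x(y_i)=x(y_j)$ for some $j<i$.*

*Proof.* The form $\omega=\mu\eta$ commutes with $\varphi$. We prove the assertion for every $\varphi$-equivariant linear form on $N_{A_n}/Q$. By reducing modulo $p$, subtracting a sum of evaluations and dividing by $p$, we may assume $n=1$.

Extend scalars to $C^\flat$, so that $\omega(g^p)=\omega(g)^p$. If $g$ vanishes at every $y_i$, then $g^{p^r}\in QN_{C^\flat}$ for large $r$, so $\omega(g)=0$. Thus $\omega$ is a unique $C^\flat$-linear combination of the evaluations at the indices not excluded in the statement. Take $g$ equal to $1$ at one of these points and $0$ at the others. Then $a_i=\omega(g^p)=\omega(g)^p=a_i^p$. ∎

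Call a $W_n(k)$-valued solution *local* if it kills $x^dN$ for some $d$. The least such $d$ is its *depth*. For a local solution put
$$\chi(\eta)=\Big\langle\sum_{p\nmid j}\eta(\operatorname{pr}t^j)\,s^j/j\Big\rangle .$$
The next proof shows that this series lies in $W_n(k)[v]$. Note that $p\chi(\eta)=\chi(\eta\bmod p^{n-1})$.

Consider a character of $k(t)$ unramified away from $t_0$. In Case T, call it *admissible* if its standard form involves only exponents $j\equiv-1\pmod m$. In Case D, call it admissible if it is dihedral.

**Lemma 4.2.**

1. *If $\chi(\eta)\ne0$, then its conductor is $|H|\cdot\operatorname{depth}(\eta)$.*
2. *Every admissible character killed by $p^n$ equals $\chi(\eta)$ for a local $W_n(k)$-valued solution $\eta$. In Case T, $\eta$ is unique.*

*Proof.* In Case T, equation (4.1) reads $\eta(t^{pj})=p\,\varphi(\eta(t^j))$. The values $\eta(t^j)$ with $p\nmid j$ and $j\equiv-1\pmod m$ are arbitrary, subject to almost all being zero, and they determine $\eta$. Both statements follow from (2.1).

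In Case D, we treat all $n$ at once by letting solutions take values in $K_0/W$. For a linear form $\lambda:N\to K_0$ killing $x^dN$, put
$$I_\lambda=\sum_{j\ge1}\lambda(t^j-t^{-j})\,s^j/j .$$
For independent variables $s,t$ we have $\sum_j(t^j-t^{-j})s^j=sb/((1-s)^2-xs)$. Since $v=s/(1-s)$, this gives
$$\frac{dI_\lambda}{dv}=\sum_{l<d}\lambda(bx^l)\,(v^2+v)^l .$$
So $I_\lambda$ is a polynomial in $v$ of degree at most $2d-1$. As $\sigma v=-1-v$, it equals $(1-\sigma)(I_\lambda/2)$ up to a constant. Hence all the characters $\langle I_\lambda\rangle$ are dihedral.

Suppose $\rho$ is such a form with values in $W$. Then $dI_\rho/dv$ has coefficients in $W$. By Taylor's formula, replacing $v=([t]-1)^{-1}$ by $[(t-1)^{-1}]$ changes $I_\rho$ by a multiple of 2. Therefore
$$\langle I_\rho/2\rangle=\Big\langle\sum_{j=1}^{2d-1}\frac{h_j}{2j}\,[t-1]^{-j}\Big\rangle,\qquad h_j\in W,\quad h_{2d-1}=\rho(bx^{d-1}).\tag{4.2}$$
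By (2.1), the $j$-th term has Swan conductor at most $j$, with equality exactly when $h_j$ is a unit.

Given $\lambda$, define $\psi\lambda=\varphi^{-1}\circ\lambda\circ\varphi$ and $\rho=2\lambda-\psi\lambda$. Then $\eta=\lambda\bmod W$ is a solution exactly when $\rho$ takes values in $W$. The part of $I_\lambda$ of odd degree in $s$ is $I_\lambda-\varphi(I_{\psi\lambda})/2$. This lies in $W\langle v\rangle[1/2]$ and is congruent to $I_\rho/2$ modulo the image of $\varphi-1$. So $\chi(\eta)$ is defined, and
$$\chi(\eta)=\langle I_\rho/2\rangle .$$
The map $\lambda\mapsto\rho$ is triangular. If $c=\lambda(bx^{d-1})$, then
$$\rho(bx^{d-1})=2c-2\cdot4^{d-1}\varphi^{-1}(c).\tag{4.3}$$

Suppose $\eta$ has depth $d\geq 1$, so $c\notin W$. If $d\ge2$, then (4.3) has valuation at most zero, so it is a unit. By (4.2) the conductor is $2d$. If $d=1$, the conductor is $2$ unless $c-\varphi^{-1}c\in W$. In that case $c\in\mathbb Q_2+W$ and the character is trivial. This proves (1). It also shows that the kernel of $\eta\mapsto\chi(\eta)$ is $\mathbb Q_2/\mathbb Z_2$.

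The right side of (4.3) is a surjective function of $c\in K_0$. So every $\rho$ arises from some $\lambda$. A nonzero admissible character has odd Swan conductor $2d-1$, by Lemma 2.3(1). By (4.2), subtracting a suitable $\langle I_\rho/2\rangle$ lowers this conductor and leaves the character admissible. By induction the character equals $\chi(\eta)$ for some $\eta$. If it is killed by $2^n$, then $2^n\eta$ lies in the kernel. The kernel is divisible, so we can adjust $\eta$ to get $2^n\eta=0$. ∎

**Proposition 4.3.** *Let $\bar\eta$ be a local $W_n(k)$-valued solution such that $\chi(\bar\eta)$ has order $p^n$. Let $d$ be its depth, and let $d'$ be the depth of $\bar\eta\bmod p^{n-1}$. Let $\eta'$ be an $A_{n-1}$-valued solution, supported on $y_1,\dots,y_{d'}\in t_0+\mathfrak m^\flat$, that reduces to $\bar\eta\bmod p^{n-1}$.*

*Then there are $y_{d'+1},\dots,y_d\in t_0+\mathfrak m^\flat$ and an $A_n$-valued solution, supported on $y_1,\dots,y_d$, that lifts both $\eta'$ and $\bar\eta$.*

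For $n=1$ we have $d'=0$ and $\eta'=0$.

*Proof.* Lift $\eta'$ to any $A_n$-linear form $\eta_0$ on $N_{A_n}/\prod_{i\le d'}(x-x([y_i]))$. Then
$$\eta_0(\varphi g)-\tilde\xi\varphi(\eta_0(g))=p^{n-1}\delta(g)$$
for elements $\delta(g)\in A/p=\mathcal O^\flat$.

Introduce $2d-d'$ unknowns $x_{d'+1},\dots,x_d,\nu_0,\dots,\nu_{d-1}$ over $\mathcal O^\flat$. Put
$$Q_1=\prod_{i\le d'}\big(x-x(y_i)\big)\prod_{i>d'}(x-x_i).$$
Let $\nu$ be the linear form on $N/Q_1$, with coefficients extended to this polynomial ring, such that $\nu(bx^l)=\nu_l$ for $l<d$. Its values are polynomials in the unknowns. Let $S\subset\mathbb A^{2d-d'}_{\mathcal O^\flat}$ be defined by the $d$ equations
$$\nu\big((bx^l)^p\big)-(\varepsilon-1)^{p-1}\nu_l^p+\delta(bx^l)=0,\qquad0\le l<d.\tag{4.4}$$

Given values of the unknowns in $\mathcal O^\flat$ or $k$, choose $y_i$ with $x(y_i)=x_i$ for $i>d'$. We have $\tilde\xi\equiv(\varepsilon-1)^{p-1}\pmod p$. So (4.4) says exactly that $\eta_0+p^{n-1}\nu$ is a solution supported on $y_1,\dots,y_d$. The solution $\bar\eta$ gives a $k$-point of $S$ with all $x_i=0$, and we must lift this point. By Lemma 2.2 it suffices to show that
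$$\dim S_k\le d-d' .$$

Fix the $x_i$ in $k$, and write $Q_1=x^{e_0}\prod_{a=1}^r(x-w_a)^{e_a}$ with the $w_a$ distinct and nonzero. Over $k$ the equations (4.4) are affine linear in $\nu$. So the fibre over $(x_i)$ is either empty or has dimension equal to the corank of the $p$-th power map on
$$N_k/Q_1=N_k/x^{e_0}\oplus\bigoplus_{a=1}^rN_k/(x-w_a)^{e_a}.$$
On each of the last $r$ summands the rank is at least one, since $b$ does not vanish there.

If the fibre is nonempty, the rank on the first summand is at least $d'$. To see this, assume $d'>0$ and take a solution in the fibre. The corresponding decomposition of $N_{W_n(k)}/Q$ is compatible with $\varphi$. So the component of this solution at $x=0$ is a local solution $\eta_1$ of depth at most $e_0$, and $\eta_1\equiv\bar\eta\pmod{p^{n-1}}$. Lemma 4.2(1) gives
$$|H|e_0-1\ \ge\ \operatorname{sw}\chi(\eta_1)\ \ge\ p\operatorname{sw}\big(p\chi(\bar\eta)\big)=p\,(|H|d'-1).$$
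In Case T, this says that the monomials $(bx^l)^p$ with $l<d'$ have degree less than $me_0$ in $t$. In Case D it gives $e_0\ge2d'$, and we have $(bx^l)^2=bx^{2l+1}$. In both cases these $d'$ elements are independent in $N_k/x^{e_0}$.

So the fibre has dimension at most $(e_0-d')+\sum_a(e_a-1)=d-d'-r$. The tuples $(x_i)$ with exactly $r$ distinct nonzero values form a set of dimension $r$. Hence $\dim S_k\le d-d'$. ∎

## 5. Construction of lifts

**Proposition 5.1.** *In Case T or D, let $\bar\chi$ be admissible of order $p^n$. Then the Galois cover $\bar Y\to\mathbb P^1_t\to\mathbb P^1_x$ defined by $\bar\chi$ lifts.*

*Proof.* Write $\bar\chi=\chi(\bar\eta)$ by Lemma 4.2. Let $d_i$ be the depth of $\bar\eta\bmod p^i$, so that $p^{n-i}\bar\chi$ has conductor $|H|d_i$.

Apply Proposition 4.3 $n$ times. This gives points $y_1,\dots,y_{d_n}$ and a solution $\eta$ lifting $\bar\eta$, such that $\eta\bmod p^i$ is supported on $y_1,\dots,y_{d_i}$. Let $a_l$ be the coefficients in Lemma 4.1. By their uniqueness, $p^i$ divides $a_l$ for $l>d_i$.

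Choose integers $c_{l,h}\equiv\kappa(h)a_l\pmod{p^n}$ for $h\in H$. Then in $A_n$,
$$\sum_{l,h}c_{l,h}\,[hy_l]^j=\mu\,\eta(\operatorname{pr}t^j)\qquad(j\ge0).$$
Taking $j=0$ and reducing to $W_n(k)$ shows that $p^n$ divides $\sum c_{l,h}$. So we may assume this sum is zero. Put
$$\Phi=\prod_{l,h}\big(t-h(y_l^\sharp)\big)^{c_{l,h}} .$$
The Kummer character $\chi$ of $Y^{p^n}=\Phi$ has three properties.

* It is unramified at the Gauss valuation and reduces to a unit multiple of $\bar\chi$, by Proposition 3.1.
* The character $p^{n-i}\chi$ has at most $|H|d_i$ branch points.
* It cuts out a Galois extension of $C(x)$. Indeed, comparing divisors shows that $\Phi(ht)$ equals $\Phi(t)^{\kappa(h)}$ modulo $p^n$-th powers.

Replace each $y_l^\sharp$ that is not algebraic over $K_0$ by an algebraic element congruent to it modulo $p^{n+2}$. This changes $\Phi$ by a $p^n$-th power in $\mathcal O\langle v\rangle$ and preserves all three properties. They then hold over a finite extension of $K_0$, and Lemma 2.1 applies. ∎

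### Proof of Theorem B(1)

Let $|P|=p^n$, and let $u_1<\dots<u_n$ be the upper jumps of $P$. Write $k[[z]]^P=k[[t]]$, with $\mathbb Z/m$ acting by $t\mapsto\gamma t$. Let $\bar\chi$ be a character defining the $P$-extension.

Pullback by $\gamma$ multiplies $\bar\chi$ by an element of $(\mathbb Z/p^n)^\times$. It also multiplies each coefficient $f_j$ of the standard form by $[\gamma]^{-j}$. So this element is congruent to $\gamma^{-j}$ modulo $p$ whenever $f_j\neq0$. Taking $j=u_1$ shows that $m\mid p-1$ and that all exponents are $\equiv-1\pmod m$. Thus $\bar\chi$ is admissible in Case T, and it defines the HKG cover. If $P'=P$, we conclude by Proposition 5.1, since every lift of the tame action is linearizable.

Otherwise let $|P/P'|=p^r$ with $r\ge1$. Linearize the action of $\mathbb Z/m$ in the given lift. The local–global principle extends that lift to a cover $\mathcal Y'\to\mathbb P^1_t\to\mathbb P^1_x$ whose first map is étale over $\mathcal O\langle v\rangle$.

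By the Riemann–Hurwitz formula, applied to the successive quotients, the first map has $u_r+1$ branch points. They lie in $|t|<1$. Write its equation as $Y^{p^r}=\prod_w(t-w)^{c_w}$, with $\sum c_w=0$. Equivariance gives $c_{\gamma w}\equiv\gamma c_w\pmod{p^r}$. In particular the branch points form $d_r=(u_r+1)/m$ free $H$-orbits.

Choose orbit representatives $w_l$ and elements $y_l\in\mathfrak m^\flat$ with $y_l^\sharp=w_l$. In Case T the map $\operatorname{pr}$ is surjective. So by the necessity part of Proposition 3.1, the form
$$g\mapsto\sum_lc_{w_l}\,g([y_l])$$
on $N$ takes values in $\mu A_r$. Dividing by $\mu$ gives a solution supported on $y_1,\dots,y_{d_r}$.

By Proposition 3.1, the character of its reduction is a unit multiple of $p^{n-r}\bar\chi$. Rescale $\bar\chi$ so that the two are equal, and write $\bar\chi=\chi(\bar\eta)$. By the uniqueness in Lemma 4.2(2), the reduction is $\bar\eta\bmod p^r$.

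Now run the proof of Proposition 5.1, starting from this solution at level $r$. The resulting $\Phi$ agrees with $\prod(t-w)^{c_w}$ modulo $p^r$-th powers, so the lift dominates $\mathcal Y'$. Since the cover is Galois, the given identification of the special fibre of $\mathcal Y'$ extends to the top. ∎

### Proof of Theorems B(2) and A

By the local–global principle, B(2) reduces to local actions of cyclic groups $P\times\mathbb Z/m$. The case $P=1$ is clear. A lift for a quotient $P''\times\mathbb Z/m'$ is the compositum of a $P''$-extension of $R[[T]]$ with the extension generated by $(T-w)^{1/m'}$, for some $|w|<1$. By B(1) with $m=1$, the first extends to a lift $R[[Z]]$ for $P$.

We may assume that $w$ is totally ramified in this lift.

* If $m'=1$, choose $w$ to be any totally ramified point.
* If $P''=1$, translate the lift for $P$.
* Otherwise, the unique fixed point of $\mathbb Z/m'$ in the given lift is fixed by $P''$. So $w$ is totally ramified for $P''$, and hence for the cyclic $p$-group $P$.

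After translating $Z$, the element $T-w$ is $Z^{|P|}$ times a unit. Adjoining its $m$-th root and normalizing gives $R[[Z^{1/m}]]$, which is the required lift. This proves B(2). Theorem A follows from B(1) and this local statement. ∎

## 6. Dihedral 2-groups

Let $p=2$. Take the HKG cover $\bar Y\to\bar Z\to\mathbb P^1_x$ of a local $D_{2^n}$-action, branched at $x=0$. Let $2e$ be the different exponent of $\bar Z\to\mathbb P^1_x$, and write $\bar\chi=(1-\sigma)\langle\bar h\rangle$ as in (2.2).

If $e=1$, then $\bar Z$ has genus zero and $\sigma$ is conjugate to $t\mapsto t^{-1}$. Proposition 5.1 in Case D then shows that the action lifts, over any algebraically closed field of characteristic 2. We deform the general case to this one.

### 6.1. Lowering the conductor costs one equation

**Lemma 6.1.** *Let $S$ be an integral noetherian scheme of characteristic $p$, and let $Z/S$ be a smooth projective curve with geometrically connected fibres. Let $\mathfrak d$ and $\mathfrak n$ be relative effective divisors of positive degree, and let $z$ be a section with $\mathfrak n+z\le\mathfrak d$.*

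*Suppose $\chi\in H^1(Z\setminus\mathfrak d,\mathbb Z/p^n)$ has conductor at most $\mathfrak n+z$ on every geometric fibre. Then the set of points of $S$ where its conductor is at most $\mathfrak n$ is locally the zero set of one function.*

*Proof.* Let $J_{\mathfrak d}$ be the relative generalized Jacobian. The conductor of $\chi$ is bounded by $\mathfrak d$ on every fibre. So relative class field theory [Gu, Theorem 1.1] attaches to $\chi$ a multiplicative étale torsor on $J_{\mathfrak d}$, under a cyclic $p$-group. On a geometric fibre, the conductor is at most $\mathfrak n$ exactly when this torsor is trivial on $K=\ker(J_{\mathfrak d}\to J_{\mathfrak n})$.

Put $\mathcal G=\ker(J_{\mathfrak n+z}\to J_{\mathfrak n})$. The map $K\to\mathcal G$ is smooth and surjective, with connected geometric fibres. By hypothesis the torsor is trivial on those fibres, so it descends to $\mathcal G$. (To check descent, work étale locally on $\mathcal G$ and choose a section of the total space of the torsor. The connected components of the fibres that meet this section form an open set, by [EGA, 15.6.5], and this open set is a trivialization.)

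Locally on $S$ we have $\mathcal G=\operatorname{Spec}\mathcal O_S[u,(1+\lambda u)^{-1}]$, with group law $u+u'+\lambda uu'$. Here $\lambda$ is the value at $z$ of a local equation of $\mathfrak n$.

Suppose $\lambda\ne0$. The generic fibre of $\mathcal G$ is then $\mathbb G_m$, on which a multiplicative étale torsor under a $p$-group is trivial. Over a discrete valuation ring dominating any given local ring of $S$, the scheme $\mathcal G$ is normal and connected, so the torsor is trivial there too. Thus the set in question is all of $S$.

Suppose $\lambda=0$, so that $\mathcal G=\mathbb G_a$. Over the perfection of an affine open subset of $S$, the torsor has a standard form $\langle\sum_{p\nmid j}w_j[u]^j\rangle$. On each geometric fibre it is multiplicative, so it has the form $Y^p-Y=ru$. Hence $w_j=0$ for $j>1$, and $w_1=[r]/p$ for a function $r$ on the perfection. A $p$-power of $r$ is the required function on $S$. ∎

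### 6.2. The deformation

Write $\bar Z$ as $y^2+y=q(x)/x^{2e}$, where $\deg q<2e$ and $q$ has a simple zero at $0$. Let $R=k[[\tau]]$, which we enlarge by finite extensions as needed. Put
$$X=\mathbb P^1_R,\qquad a=\prod_{i=1}^e(x-\tau^i),\qquad\Delta=\{a=0\}.$$
Let $\pi:Z\to X$ be the double cover $y^2+y=q/a^2$. Over the affine line it is $z^2+az=q$, with $z=ay$. It is étale outside $\Delta$, and $Z$ is smooth over $R$ because $q'(0)\ne0$. Its different is generated by $a$. So its generic fibre has $e$ branch points, each with different exponent $2$.

On any geometric fibre, the conductor of a dihedral character $\chi$ is the pullback of a divisor $\mathfrak c(\chi)$ on $X$, by Lemma 2.3(1). The rest of Lemma 2.3 applies at each point of $X$, with the multiplicity of $\Delta$ in the role of $e$. Put $d_i=c(2^{n-i}\bar\chi)$.

**Proposition 6.2.** *There are divisors $D^{(1)}\le\dots\le D^{(n)}$ on $X$, with $D^{(i)}$ a sum of $d_i$ sections specializing to $0$, and a Witt vector*
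$$h\in W_n\big(\mathcal O(Z\setminus\pi^{-1}(\Delta+D^{(n)}))\big)$$
*reducing to $\bar h$, such that $\chi=(1-\sigma)\langle h\rangle$ satisfies $\mathfrak c(2^{n-i}\chi)\le D^{(i)}$ on both geometric fibres.*

*Proof.* We use induction on $n$. Suppose $h'$, $\chi'$ and $D'=D^{(n-1)}$ have been found for the truncation of $\bar h$. For $n=1$ they are all zero. Put $d'=\deg D'$ and $r=d_n-d'$. We may assume that the sections in $\Delta+D'$ lift to $Z$.

**A family of characters.** The scheme $Z\setminus\pi^{-1}(\Delta+D')$ is affine. So we can append a coordinate to $h'$ and obtain a vector $h_0$ reducing to $\bar h$. Put $\chi_0=(1-\sigma)\langle h_0\rangle$. Choose $B'\ge D'$, supported on $\Delta+D'$, such that $\mathfrak c(\chi_0)\le2B'+\Delta$ on both fibres.

Let $z_1,\dots,z_r$ be variable points of $Z$, with images $x_1,\dots,x_r\ne\infty$ in $X$. Put
$$D=D'+\sum_i(x_i),\qquad B=B'+\sum_i(x_i),\qquad M=\deg(B+\Delta).$$
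Let $\Pi$ be the monic polynomial with divisor of zeros $B+\Delta$. Let $g$ be a variable polynomial of degree less than $M$, and put
$$f=\frac{x\,g(x^2)}{\Pi(x)^2},\qquad h=h_0+V^{n-1}(yf),\qquad\chi=(1-\sigma)\langle h\rangle=\chi_0+\pi^*\langle f\rangle .$$
Here $\langle f\rangle$ is the Artin–Schreier character, so $2\chi=\chi'$.

The parameters $(z_i,g)$ form a regular scheme $S_0$. Let $s_0$ be its closed point where $\tau=0$, all $x_i=0$ and $g=0$. Then $S_0$ has dimension $1+r+M$ at $s_0$, and the character at $s_0$ is $\bar\chi$. By Lemma 2.3(4), we have $\mathfrak c(\chi)\le2B+\Delta$ on every geometric fibre over $S_0$.

**Lowering the conductor to $D$ with $M$ equations.** Suppose $\mathfrak c(\chi)\le E+w$ on an integral subscheme through $s_0$. Here $E\ge D$ and $E+w\le 2B+\Delta$, and $w$ is one of the sections above. Lift $w$ to a section $z$ of $Z$. The conductor of $\chi$ is a pullback, so it is at most $\pi^*(E+w)-z$ exactly when $\mathfrak c(\chi)\le E$.

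By Lemma 6.1, this condition is given by one equation near $s_0$. It holds at $s_0$, where $\mathfrak c(\bar\chi)=D$. Passing to an irreducible component through $s_0$ therefore lowers the dimension by at most one.

In passing from $2B+\Delta$ to $2D+\Delta$, every second step needs no equation. Indeed, suppose $B_1\ge D$ and $\mathfrak c(\chi)\le2B_1+\Delta+w$ on some fibre. If equality held at $w$, then by Lemma 2.3(3) the multiplicity of $\mathfrak c(2\chi)$ at $w$ would exceed that of $B_1$. This contradicts $\mathfrak c(\chi')\le D'$. So $\mathfrak c(\chi)\le2B_1+\Delta$.

Hence $\deg(B-D)$ equations lower the bound to $2D+\Delta$. Another $\deg(D+\Delta)$ equations lower it to $D$. The total is $M$. We obtain an integral subscheme $S$, of dimension at least $r+1$ at $s_0$, on which $\mathfrak c(\chi)\le D$.

**The special fibre of $S$ has dimension at most $r$.** Fix the $x_i$ in $k$. Let $D$ have multiplicity $\nu_0$ at $0$ and multiplicities $\nu_1,\dots,\nu_b$ at $b$ other points. The set of $g$ with $\mathfrak c(\chi)\le D$ is empty or a coset of the group
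$$\Gamma=\{g:\mathfrak c(\pi^*\langle f\rangle)\le D\}.$$
Assume it is nonempty. If $d'>0$, then Lemma 2.3(2) gives $\nu_0\ge2d'+e-1$.

The homomorphism $g\mapsto\langle f\rangle$ has finite kernel. Indeed, an element of the kernel satisfies $xg(x^2)=u^2+u\Pi$ for some $u=\sum_{i<M}u_ix^i$. Comparing coefficients of even degree expresses each $u_i^2$ as a linear form in $u$. These equations have finitely many solutions. Also, the coefficients of the standard form of $\langle f\rangle$ at its poles are additive polynomials in 2-power roots of the coefficients of $g$. So we can bound $\dim\Gamma$ by counting these coefficients.

Let $g\in\Gamma$. Add $\vartheta_0$ to $\langle f\rangle$ if this lowers its conductor at $0$. Let $2j_0,\dots,2j_b$ be the resulting conductors at the points of $D$. A conductor $2j$ allows $j$ coefficients. Lemma 2.3(4) gives
$$j_0\le\min\Big(\nu_0,\Big\lfloor\frac{\nu_0+e}{2}\Big\rfloor\Big)\le\nu_0-d',\qquad j_i\le\Big\lfloor\frac{\nu_i}2\Big\rfloor\le\nu_i-1\quad(i\ge1),$$
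and there is no ramification elsewhere. Hence $\dim\Gamma\le r-b$. The points $z_i$ contribute $b$ parameters, so $\dim S_k\le r$.

Since $\dim S\ge r+1$, the integral scheme $S$ is flat over $R$. It therefore has a point through $s_0$ with values in a finite extension of $R$. This point gives $h$ and $D^{(n)}=D$. ∎

### 6.3. Proof of Theorem C

We may assume $e\ge2$. Then $\bar Z$ has genus at least 1, so $\bar Y$ has genus at least 2.

The character $\chi$ of Proposition 6.2 satisfies $\sigma\chi=-\chi$, so it defines a Galois cover of $X$. By Lemma 2.1 we obtain a smooth curve $\mathcal Y$ over a finite extension of $k[[\tau]]$, with an action of $D_{2^n}$ and with special fibre $\bar Y$.

On the geometric generic fibre of $\mathcal Y$, each inertia group is either cyclic or dihedral with $e=1$. All these local actions lift, by Theorem A and Case D of Proposition 5.1. By the local–global principle, the geometric generic fibre lifts to characteristic zero.

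Let $\mathcal H$ be the $W$-scheme of finite type parametrizing tricanonically embedded smooth curves of this genus with a faithful $D_{2^n}$-action. A tricanonical embedding of $\mathcal Y$ defines a map from its base to $\mathcal H$. The embedding lifts along with the geometric generic fibre. So the generic point maps into the closure of $\mathcal H[1/2]$, and hence so does the closed point.

This closure is flat and of finite type over $W$, so each of its $k$-points lifts to a finite extension of $W$. Thus $\bar Y$ lifts with its action. Completing at the ramified point lifts the local action. ∎

## References

* [BMS] B. Bhatt, M. Morrow, P. Scholze, *Integral p-adic Hodge theory*, Publ. Math. IHÉS 128 (2018).
* [BoW] I. Bouw, S. Wewers, *The local lifting problem for dihedral groups*, Duke Math. J. 134 (2006).
* [BWZ] I. Bouw, S. Wewers, L. Zapponi, *Deformation data, Belyi maps, and the local lifting problem*, Trans. AMS 361 (2009).
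* [BrW] L. Brewis, S. Wewers, *Artin characters, Hurwitz trees and the lifting problem*, Math. Ann. 345 (2009).
* [CGH1] T. Chinburg, R. Guralnick, D. Harbater, *Oort groups and lifting problems*, Compos. Math. 144 (2008).
* [CGH2] T. Chinburg, R. Guralnick, D. Harbater, *The local lifting problem for actions of finite groups on curves*, Ann. Sci. ÉNS 44 (2011).
* [Da] H. Dang, *The refined local lifting problem for cyclic covers of order four*, arXiv:2107.01780; *Deforming cyclic covers in towers*, arXiv:2010.13614; *The Hurwitz tree obstruction for the refined local lifting problem*, arXiv:2405.01845.
* [DDKOT] H. Dang, S. Das, K. Karagiannis, A. Obus, V. Thatte, *Local Oort groups and the isolated differential data criterion*, arXiv:1912.12797.
* [DV] H. Dang, A. Vasiu, *On lifting representations and actions on curves of the metacyclic groups $C_{p^s}\rtimes C_m$*, arXiv:2609.03191.
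* [EGA] A. Grothendieck, J. Dieudonné, *Éléments de géométrie algébrique* IV₃, Publ. Math. IHÉS 28 (1966).
* [GM] B. Green, M. Matignon, *Liftings of Galois covers of smooth curves*, Compos. Math. 113 (1998).
* [Gu] Q. Guignard, *On the ramified class field theory of relative curves*, arXiv:1804.02243.
* [Ka] N. Katz, *Local-to-global extensions of representations of fundamental groups*, Ann. Inst. Fourier 36 (1986).
* [KR] J. Kalita, A. Ray, *The local lifting conjecture for dihedral groups of order $2p^n$*, arXiv:2611.29297.
* [KT] A. Kontogeorgis, A. Terezakis, *An obstruction to the local lifting problem*, arXiv:2304.08377.
* [Ma] S. Matsuda, *Local indices of p-adic differential operators corresponding to Artin–Schreier–Witt coverings*, Duke Math. J. 77 (1995).
* [O1] A. Obus, *A generalization of the Oort conjecture*, arXiv:1502.07623.
* [O2] A. Obus, *The local lifting problem for $A_4$*, Algebra Number Theory 10 (2016).
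* [O3] A. Obus, *Lifting of curves with automorphisms*, arXiv:1703.01191.
* [OW] A. Obus, S. Wewers, *Cyclic extensions and the local lifting problem*, Ann. of Math. 180 (2014).
* [Pa] G. Pagot, *Relèvement en caractéristique zéro d'actions de groupes abéliens de type $(p,\dots,p)$*, thesis, Bordeaux (2002).
* [Po] F. Pop, *The Oort conjecture on lifting covers of curves*, Ann. of Math. 180 (2014).
* [Pu] A. Pulita, *Rank one solvable p-adic differential equations and finite abelian characters via Lubin–Tate groups*, Math. Ann. 337 (2007).
* [Sa] M. Saïdi, *Fake liftings of Galois covers between smooth curves*, arXiv:1010.1311.
* [Se] J.-P. Serre, *Sur les corps locaux à corps résiduel algébriquement clos*, Bull. SMF 89 (1961).
* [SOS] T. Sekiguchi, F. Oort, N. Suwa, *On the deformation of Artin–Schreier to Kummer*, Ann. Sci. ÉNS 22 (1989).
* [St] *The Stacks Project*.
* [Te] M. Temkin, *Metric uniformization of morphisms of Berkovich curves*, Adv. Math. 317 (2017).
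* [We] B. Weaver, *The local lifting problem for $D_4$*, arXiv:1706.03751.
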